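\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{claim}{Claim}

\newcommand{\PSPACE}{\textup{\textsf{PSPACE}}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Js}{\mathcal{J}}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Art}{Art}

\begin{document}

\title[Slide moves and Coxeter groups]{Slide moves and the complexity of
the isomorphism problem for Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the isomorphism problem for Coxeter groups, recently proved
to be decidable, is \PSPACE--complete. For the lower bound we make an edge
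of a graph of finite groups carry out a computation as it slides. For the
upper bound we factor isomorphisms into moves that can be computed from
the Coxeter matrix and do not enlarge it. We also show that the
isomorphism problem for Artin groups is \PSPACE--hard, that the uniform
conjugacy problem for Coxeter groups is \PSPACE--complete, and that two
Coxeter matrices can be exponentially many twists apart.
\end{abstract}

\maketitle

\section{Introduction}\label{sc:intro}

A Coxeter group is described by a finite matrix, and different matrices
can describe isomorphic groups. The main source of examples is the
\emph{twist} of Brady, McCammond, M\"uhlherr and Neumann \cite{BMMN}. Work
of Howlett and M\"uhlherr \cite{HM} and of Marquis and M\"uhlherr
\cite{MM} reduced the isomorphism problem for Coxeter groups to
M\"uhlherr's Twist Conjecture \cite{Mu}. After a series of partial results,
including \cite{MW,CM,RT,CP}, the conjecture was proved in 2026 by
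Fioravanti \cite{Fi}. The isomorphism problem is therefore decidable.

This leaves the question of how hard it is. For right-angled Coxeter
groups it is the graph isomorphism problem \cite{Ra}, which can be solved
in quasi-polynomial time \cite{Ba}. We know of no stronger lower bound in
the literature for general Coxeter groups. The answer is as follows.

\begin{theorem}\label{th:main}
Deciding whether two Coxeter matrices define isomorphic Coxeter groups is
\PSPACE--complete. It remains so for matrices that define virtually free
groups and have all off-diagonal entries in $\{2,3,\infty\}$.
\end{theorem}

The idea comes from deformation spaces of trees. Clay and Forester
\cite{CF} join any two reduced trees in a deformation space by local
moves, without leaving the set of reduced trees. In the non-ascending case
only \emph{slide moves} are needed (see also \cite{Fo,GL}), so all the
graphs along the way have the same number of edges. Thus isomorphism
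becomes a reachability problem among objects of a fixed size. We use this
point of view in both directions. In Section \ref{sc:tokens} we build a
graph of finite groups in which the slides of one edge imitate the sliding
token puzzle of Hearn and Demaine \cite{HD}. In Section \ref{sc:factor} we
join matrices of isomorphic Coxeter groups by computable moves of constant
rank. S\'enizergues and Wei\ss\ \cite{SW} used slides in a similar way to
obtain a polynomial space algorithm for virtually free groups given as
finite extensions of free groups. Their input can be exponentially larger
than a Coxeter matrix.

The upper bound rests on Fioravanti's preprint and on the theorem of
Howlett and M\"uhlherr, as does decidability itself. The second of these is
stated in \cite{Mu}, but its proof is in the unpublished manuscript
\cite{HM}. The lower bound uses neither, and it applies equally to Artin
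groups.

\begin{theorem}\label{th:artin}
Deciding whether two Coxeter matrices define isomorphic Artin groups is
\PSPACE--hard, even for matrices of type FC with all off-diagonal entries
in $\{2,3,\infty\}$.
\end{theorem}

The paper ends with two applications. The conjugacy problem for Coxeter
groups is \PSPACE--complete when the group is part of the input (Corollary
\ref{co:conj}). Also, the number of twists needed to pass between two
twist-equivalent matrices can be exponential in their rank (Corollary
\ref{co:exp}).

\section{Coxeter matrices and moves}\label{sc:def}

A \emph{Coxeter matrix} on a finite set $S$ is a symmetric matrix
$M=(m_{st})$ with $m_{ss}=1$ and $m_{st}\in\{2,3,\ldots,\infty\}$ for
$s\neq t$. Its \emph{rank} is $|S|$. The Artin group $\Art(M)$ is generated
by $S$, with a relation $sts\cdots=tst\cdots$ ($m_{st}$ letters on each
side) for each finite $m_{st}$. The Coxeter group $W(M)$ is obtained by
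adding the relations $s^2=1$. A finite subset $S$ of a group $W$ is a
\emph{Coxeter generating set} if it gives $W$ a presentation of this form,
and then the conjugates of its elements are the \emph{$S$--reflections}.
Matrix entries are written in unary, although the proof of Theorem
\ref{th:main} works equally well in binary. We refer to \cite{Hu} for the
basic theory.

Distinct $s,t\in S$ are \emph{adjacent} if $m_{st}<\infty$, in which case
$\{s,t\}$ is an \emph{edge} with \emph{label} $m_{st}$. This makes $S$ the
vertex set of a graph, the \emph{defining graph}, to which the words
\emph{clique} and \emph{connected} refer. For $J\subseteq S$ let
$W_J=\langle J\rangle$, and let $J^\perp$ be the set of elements of $S-J$
that commute with every element of $J$. The conjugates of the subgroups
$W_J$ are the \emph{$S$--parabolic} subgroups. The set $J$ is
\emph{irreducible} if it cannot be partitioned into two non-empty sets
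that commute with each other. It is \emph{spherical} if $W_J$ is finite,
and then $w_J$ denotes the longest element of $W_J$. The matrix has
\emph{type FC} if every clique is spherical.

A \emph{star of groups} is a graph of groups whose graph consists of a
central vertex joined by one edge to each of several leaves. All of our
changes of generating set come from the following observation.

\begin{lemma}\label{lm:glue}
Let $W$ be the fundamental group of a finite star of groups with central
group $W_0$, leaf groups $W_i$ and edge groups $C_i$. Let $S_0$ and $S_i$
be Coxeter generating sets of $W_0$ and $W_i$. Suppose that $C_i$ is
generated by $L_i\subseteq S_i$, and that $w_iL_iw_i^{-1}\subseteq S_0$ for
some $w_i\in W_0$. Then $S_0\cup\bigcup_i w_iS_iw_i^{-1}$ is a Coxeter
generating set of $W$, and each of its edges lies in $S_0$ or in some
$w_iS_iw_i^{-1}$.
\end{lemma}

\begin{proof}
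Conjugating $W_i$ and $C_i$ by $w_i$ only changes the fundamental domain
in the Bass--Serre tree. The presentation of the resulting amalgam is the
required Coxeter presentation.
\end{proof}

\begin{definition}\label{def:twist}
Let $J\subseteq S$ be irreducible and spherical, and let $B$ be a union of
connected components of $S-(J\cup J^\perp)$. The \emph{twist} of $B$ along
$J$ replaces $B$ by $w_JBw_J$. The result is a Coxeter generating set
\cite{BMMN}. Its matrix is obtained by replacing $m_{bj}$ with
$m_{b\sigma(j)}$ for $b\in B$ and $j\in J$, where $\sigma$ is the
permutation $j\mapsto w_Jjw_J$ of $J$. This permutation can be read from
the type of $J$.
\end{definition}

\begin{definition}\label{def:red}
Let $k\geq 3$ be odd and let $J\subseteq S$ have type $I_2(2k)$ or $B_k$.
Let $\{s,t\}$ be the edge of $J$ with even label greater than $2$, named
so that $s$ commutes with $J-\{t\}$. Suppose that every element of $S-J$
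adjacent to $s$ lies in $J^\perp$. A \emph{reduction} replaces $s$ by the
two elements $sts$ and $w_J$. The result is a Coxeter generating set, in
which $J$ has become a set of type $I_2(k)\times A_1$ or $D_k\times A_1$.
A matrix is \emph{reduced} if it admits no reduction.
\end{definition}

\begin{remark}\label{rm:red}
A reduction raises the rank by one, removes an even label greater than
$2$, and creates no such label. Hence any matrix can be converted in
polynomial time into a reduced matrix defining the same Coxeter group.
\end{remark}

\begin{theorem}[Howlett--M\"uhlherr {\cite{HM}}]\label{th:HM}
If $M$ and $M'$ are reduced and $W(M)\cong W(M')$, then some isomorphism
takes the standard generators of $W(M)$ to reflections of $W(M')$.
\end{theorem}

For this statement see \cite[Theorem 4.3(b)]{Mu} and \cite[Appendix
B]{CP}.

Now let $S$ and $R$ be Coxeter generating sets of $W$ such that $S$
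consists of $R$--reflections. Each $s\in S$ has a pair of unit roots
$\pm\alpha_s$ in the geometric representation of $(W,R)$. An edge of $S$
is \emph{$R$--sharp} if it is conjugate to an edge of $R$.

\begin{lemma}\label{lm:sharp}
A spherical set $X\subseteq S$ is conjugate to a subset of $R$ if and only
if $|(\alpha_s,\alpha_t)|=\cos(\pi/m_{st})$ for all distinct $s,t\in X$.
In particular, edges with label at most $4$ are $R$--sharp, and $X$ is
conjugate to a subset of $R$ if all of its edges are $R$--sharp.
\end{lemma}

\begin{proof}
The condition is clearly necessary. Suppose that it holds. The group $W_X$
is $R$--parabolic \cite[Lemma 5.1]{Mu}. The edges of $X$ with label at
least $3$ form a forest, so signs can be chosen with
$(\alpha_s,\alpha_t)=-\cos(\pi/m_{st})$ throughout. These roots form a
simple system for the finite reflection group $W_X$, and any two simple
systems are conjugate.
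\end{proof}

We need two more results about this situation. The first is used in the
form that follows from \cite[Corollary 2.6]{CP} and Lemma \ref{lm:sharp}.

\begin{theorem}[Caprace--M\"uhlherr \cite{CM}]\label{th:CM}
Every edge of $S$ that lies in an irreducible non-spherical clique is
$R$--sharp.
\end{theorem}

\begin{theorem}[Fioravanti \cite{Fi}]\label{th:Fi}
If every edge of $S$ is $R$--sharp, then $R$ is obtained from $S$ by a
finite sequence of twists and a conjugation.
\end{theorem}

\section{Sliding edges and sliding tokens}\label{sc:tokens}

Recall that in a graph of groups, an edge may slide over a neighboring
edge whenever its group is contained in the group of that edge
\cite[Definition 2.2]{CF}. We use this containment as a test, and
conjugation in the vertex group at the far end as the operation performed
when the test succeeds.

\begin{definition}\label{def:token}
A \emph{token system} consists of a finite set $Z$ of \emph{places} and a
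finite set $F$ of \emph{gates}. Each gate $f$ comes with a subset
$Z_f\subseteq Z$ and two distinct places $p_f,q_f\in Z_f$. A
\emph{configuration} is a subset $A\subseteq Z$. If $A\subseteq Z_f$, a
\emph{step} through $f$ replaces $A$ by its image under the transposition
of $p_f$ and $q_f$. Two configurations are \emph{equivalent} if they are
joined by a sequence of steps.
\end{definition}

Hearn and Demaine \cite{HD} proved that the following problem is
\PSPACE--complete. Given a finite graph and two independent sets of
vertices of equal size, decide whether one can be turned into the other by
repeatedly moving a single vertex of the set along an edge to a vertex
outside the set, keeping the set independent throughout.

This is a special case of equivalence of configurations. Let $Z$ be the
vertex set, and for each edge $f$ with endpoints $p_f,q_f$ let $Z_f$
consist of $p_f$, $q_f$ and all vertices joined to neither of them. The
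non-trivial steps from an independent set are exactly the legal moves. So
it is \PSPACE--hard to decide whether two configurations of equal size are
equivalent.

\begin{definition}\label{def:matrix}
Given a token system, let $M_0$ be the following Coxeter matrix on
$S_0=Z\sqcup\{x_f\mid f\in F\}$. Any two places are joined by an edge with
label $2$. The generator $x_f$ is joined to $p_f$ and $q_f$ with label $3$,
and to the rest of $Z_f$ with label $2$. There are no other edges.

Let $N=|Z|+2$. For configurations $A$ and $A'$, the matrix $M(A,A')$ is
obtained by adding two sets $Y,Y'$, each of $N$ new generators, and edges
with label $2$ that make $A\cup Y$ and $A'\cup Y'$ into cliques.
\end{definition}

We treat Coxeter and Artin groups together. Let $G(M)$ denote either
$W(M)$ or $\Art(M)$, and let $C$ be $\ZZ/2$ or $\ZZ$ accordingly. Write
$G_X$ for the subgroup generated by a set $X$ of standard generators.

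Comparing presentations shows that $G(M_0)$ is the fundamental group of a
star of groups. The central group is $G_Z\cong C^{|Z|}$. For each gate $f$
there is an edge with group $G_{Z_f}$. The corresponding leaf group is the
direct product of $C^{|Z_f|-2}$ with $\langle p_f,x_f,q_f\rangle$, which is
$\Sym(4)$ or the braid group on four strands. For $G(M(A,A'))$ there are
two more edges, with groups $G_A$ and $G_{A'}$ and leaf groups
$G_A\times C^N$ and $G_{A'}\times C^N$. In particular $W(M_0)$ and
$W(M(A,A'))$ are virtually free, and both matrices have type FC.

Suppose that $A'\subseteq Z_f$. Then the edge carrying $G_{A'}$ can slide
over the edge of $f$. At the leaf it can be conjugated by
\[
\Delta_f=p_fx_fq_fp_fx_fp_f ,
\]
which exchanges $p_f$ with $q_f$ and commutes with the rest of $Z_f$. After
sliding back, it has taken one step through $f$. The next lemma says that
no other motion is possible. For Coxeter groups it could also be deduced
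from the conjugacy criteria of Deodhar \cite{De} and Richardson \cite{Ri}.
We write $z_D$ for the product of the elements of a configuration $D$.

\begin{lemma}\label{lm:conj}
Let $G$ be $G(M_0)$ or $G(M(A,A'))$, and let $D,D'$ be configurations. The
following are equivalent:
\begin{enumerate}
\item $D$ and $D'$ are equivalent, \label{c1}
\item $G_D$ and $G_{D'}$ are conjugate in $G$, \label{c2}
\item $z_D$ and $z_{D'}$ are conjugate in $G$. \label{c3}
\end{enumerate}
\end{lemma}

\begin{proof}
The elements $\Delta_f$ show that \eqref{c1} implies \eqref{c2} and
\eqref{c3}. For the converses we may pass to the quotient $W=W(M_0)$, by
killing $Y$, $Y'$ and the squares of the generators. The reflections of
$W$ that lie in $W_D$ are exactly the elements of $D$, so in $W$ condition
\eqref{c2} implies \eqref{c3}.

Suppose then that $g^{-1}z_Dg=z_{D'}$ with $g\in W$. Let $v$ be the vertex
of the Bass--Serre tree corresponding to the central group $W_Z$. The
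element $z_D$ fixes the path from $v$ to $gv$. Write the translates of $v$
along this path as $h_0v,\ldots,h_nv$, where $h_0=1$ and
$h_{i+1}=h_ia_ib_i$, with $a_i\in W_Z$ and $b_i$ in the leaf group of a
gate $f_i$. Each $h_i^{-1}z_Dh_i$ lies in $W_Z$, and so equals $z_{D_i}$
for a unique configuration $D_i$. We have $D_0=D$, and $D_n=D'$ because
$W_Z$ is abelian.

Since $z_D$ fixes the two edges between $h_iv$ and $h_{i+1}v$, both $D_i$
and $D_{i+1}$ lie in $Z_{f_i}$, and $z_{D_{i+1}}=b_i^{-1}z_{D_i}b_i$. Put
$p=p_{f_i}$ and $q=q_{f_i}$. Among the elements $1,p,q,pq$ of $\Sym(4)$,
the only two that are conjugate are $p$ and $q$. Hence $D_{i+1}$ equals
$D_i$ or is obtained from it by a step.
\end{proof}

An isomorphism need not respect the places. This is the reason for using
two additional edges: their position relative to each other is visible in
the abstract group.

\begin{theorem}\label{th:hard}
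Let $A,A'$ be configurations of equal size. The groups $G(M(A,A))$ and
$G(M(A,A'))$ are isomorphic if and only if $A$ and $A'$ are equivalent.
\end{theorem}

\begin{proof}
If $A$ and $A'$ are equivalent, choose $g\in G(M_0)$ with
$gG_Ag^{-1}=G_{A'}$. Sending $y\mapsto gyg^{-1}$ for $y\in Y'$, and fixing
the other generators, defines an isomorphism $G(M(A,A'))\to G(M(A,A))$.

For the converse let $k=|A|$ and $G=G(M(A,A'))$. Let $T$ be the
Bass--Serre tree of the splitting
\[
G=(G_A\times C^N)\ast_{G_A}G(M_0)\ast_{G_{A'}}(G_{A'}\times C^N).
\]
A vertex of $T$ is \emph{outer} if it corresponds to the first or last
factor. Call a subgroup of $G$ \emph{big} if it is maximal among the
subgroups isomorphic to $C^{N+k}$.

\begin{claim}
The big subgroups are the stabilizers of the outer vertices.
\end{claim}

\begin{proof}[Proof of Claim]
Let $H\cong C^{N+k}$. In the Coxeter case $H$ is finite and fixes a vertex.
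In the Artin case it also fixes a vertex, since otherwise it would act by
translations on a line, and a subgroup of rank $N+k-1>k$ would fix an
edge. The fixed vertex is unique, as $H$ does not embed in $C^k$.

It remains to see that $H$ does not embed in $G(M_0)$. A finite subgroup
of $W(M_0)$ is conjugate into a vertex group of the star of groups, and
elementary abelian $2$--subgroups of these have rank at most $|Z|$. In
$\Art(M_0)$ the vertex groups have cohomological dimension at most $|Z|+1$,
because the braid group on four strands has dimension $3$, and the edge
groups have dimension at most $|Z|$. So $\Art(M_0)$ has dimension at most
$|Z|+1<N$.
\end{proof}

Consider the following property of a group: there are non-conjugate big
subgroups $H,H'$ such that $H\cap H'$ is isomorphic to $C^k$ and is a
direct factor of both. It holds in $G(M(A,A))$, with $H=G_{A\cup Y}$ and
$H'=G_{A\cup Y'}$. So if the two groups are isomorphic, it holds in $G$.

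By the Claim, $H$ and $H'$ then stabilize outer vertices of $T$ in
different orbits, and $H\cap H'$ fixes the path between them. The
stabilizers of the two end edges of this path are conjugates of $G_A$ and
$G_{A'}$. Each is isomorphic to $C^k$ and lies between $H\cap H'$ and one
of $H,H'$. It therefore equals $H\cap H'$: in the Coxeter case by
comparing orders, and in the Artin case because a direct factor of a free
abelian group has finite index in no larger subgroup. Thus $G_A$ and
$G_{A'}$ are conjugate, and Lemma \ref{lm:conj} applies.
\end{proof}

The matrices $M(A,A)$ and $M(A,A')$ can be written down in polynomial
time. This proves Theorem \ref{th:artin} and the lower bound in Theorem
\ref{th:main}.

\section{Factoring isomorphisms}\label{sc:factor}

To pass from Theorem \ref{th:HM} to Theorem \ref{th:Fi} one has to make
all edges sharp. Marquis and M\"uhlherr \cite{MM} showed that this is
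possible, after Ratcliffe and Tschantz \cite{RT} had treated chordal
graphs and found that the matrix may change in the process. We need a
version that is an operation on matrices alone, with a bound on its cost.
We give it a direct proof, in Lemma \ref{lm:flex} and Proposition
\ref{prop:deform}.

Let $S$ be a Coxeter generating set of $W$, with matrix $M$, and let
$e=\{r,s\}$ be an edge with label $m\geq5$. Let $\Js$ be the set of
irreducible cliques containing $e$. For $J\in\Js$ let $\st(J)$ consist of
$J$ and all elements adjacent to every element of $J$. By the
classification of finite Coxeter groups, a spherical member of $\Js$ other
than $e$ has type $H_3$ or $H_4$, and can exist only if $m=5$.

\begin{definition}\label{def:flex}
Let $\Gamma$ be a graph with vertex set $S$ that contains the defining
graph. The edge $e$ is \emph{$\Gamma$--flexible} if every $J\in\Js$ is
spherical, and no $\Gamma$--connected subset of $S-\st(J)$ contains a
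$\Gamma$--neighbor of every element of $J$. Here $\Js$ and $\st(J)$ still
refer to the defining graph. When $\Gamma$ is the defining graph we simply
say that $e$ is \emph{flexible}.
\end{definition}

The extra edges of $\Gamma$ are needed only for an induction. The next
proof follows a connected union of walls, a technique taken from
\cite{MW,CP}.

\begin{lemma}\label{lm:flex}
Let $R$ be a Coxeter generating set of $W$ such that $S$ consists of
$R$--reflections. If $e$ is not $R$--sharp, then it is flexible.
\end{lemma}

\begin{proof}
Every $J\in\Js$ is spherical by Theorem \ref{th:CM}. Suppose that
$D\subseteq S-\st(J)$ is connected and contains a neighbor of every element
of $J$.

Regard roots as linear functions on the interior of the Tits cone of
$(W,R)$. The zero set of a root is the \emph{wall} of its reflection. Walls
are convex, and two walls meet if and only if their reflections generate a
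finite group. Let $\Omega$ be the union of the walls of the elements of
$D$. It is connected, and it meets the wall of every $j\in J$.

Call a reflection $\rho\in W_J$ \emph{full} if it lies in no $W_I$ with
$I\subsetneq J$. If $d\in D$ and $I$ is the set of its neighbors in $J$,
then $I\neq J$ and $W_{J\cup\{d\}}=W_J\ast_{W_I}W_{I\cup\{d\}}$, so that
$\rho d$ has infinite order. Hence $\Omega$ misses the wall of every full
reflection.

If $J=e$, then $\Omega$ meets the walls of $r$ and $s$ and no other wall
of the dihedral group $W_e$. These two walls therefore bound a sector of
angle $\pi/m$, and $e$ is $R$--sharp by Lemma \ref{lm:sharp}, a
contradiction.

Otherwise $J$ is $\{r,s,t\}$ or $\{r,s,t,u\}$, named so that $m_{rs}=5$ and
$m_{st}=m_{tu}=3$. Let $\epsilon_j$, for $j\in J$, be the simple roots in
the geometric representation of $(W_J,J)$. Put $\tau=(1+\sqrt5)/2$, so that
$2(\epsilon_r,\epsilon_s)=-\tau$, and let $a\mapsto\bar a$ be the
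non-trivial automorphism of $\mathbb{Q}(\sqrt5)$. Since $e$ is not
$R$--sharp, $2|(\alpha_r,\alpha_s)|=2\cos(2\pi/5)=|\bar\tau|$. We can thus
choose signs so that
$(\alpha_i,\alpha_j)=\overline{(\epsilon_i,\epsilon_j)}$ for all
$i,j\in J$. The map
\[
\beta=\sum a_j\epsilon_j\ \longmapsto\ \bar\beta=\sum\bar a_j\alpha_j
\]
is then $W_J$--equivariant, and takes a root of $(W_J,J)$ to a root of
$(W,R)$ with the same reflection.

Let $\Psi$ be the set of roots of $(W_J,J)$ whose coefficients are all
strictly positive. For $\beta\in\Psi$ the reflection is full, so
$\bar\beta$ has a constant non-zero sign on $\Omega$. If
$(\beta,\epsilon_j)<0$, then $j\beta$ lies in $\Psi$ and has a larger sum of
coefficients. It has the same sign, because $\bar\beta$ and $j\bar\beta$
agree on the wall of $j$. Repeating this leads to a dominant root, and
there is only one, since the roots of $H_3$ or $H_4$ form a single orbit.
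So the sign is the same for all $\beta\in\Psi$.

Let $\gamma=\sum_{j\neq r}\epsilon_j$. Applying $t$, and then $u$ if
present, to $s\epsilon_r$ and $r\epsilon_s$ shows that
$\epsilon_r+\tau\gamma$ and $\tau\epsilon_r+\gamma$ lie in $\Psi$. At a
point $\xi\in\Omega$ on the wall of $r$, their images take the values
$\bar\tau\bar\gamma(\xi)$ and $\bar\gamma(\xi)$. As $\bar\tau<0$, this is a
contradiction.
\end{proof}

Suppose from now on that all members of $\Js$ are spherical. Fix an
automorphism $\theta_e$ of $W_e$ that takes each of $r,s$ to a
$W_e$--conjugate of itself. When $m=5$, the pairs of distinct reflections of
$W_e$ fall into two conjugacy classes, and we require $\theta_e$ to
exchange them. Such a $\theta_e$ will be called \emph{admissible}.

The next lemma provides an automorphism $\theta_J$ of $W_J$ for each
remaining $J\in\Js$. If $X=J\cup P$ with $J\in\Js$ and
$P\subseteq J^\perp$, we write $\theta_X$ for the automorphism of $W_X$
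that equals $\theta_J$ on $J$ and fixes $P$ pointwise.

\begin{lemma}\label{lm:finite}
There are reflection-preserving automorphisms $\theta_J$ of the groups
$W_J$, $J\in\Js$, with $\theta_e$ as given, such that for each
$I\subsetneq J$ some $w\in W_J$ satisfies the following.
\begin{enumerate}
\item If $e\not\subseteq I$, then $wxw^{-1}=\theta_J(\pi(x))$ for all
$x\in I$, where $\pi\colon I\to J$ is an injection. \label{f1}
\item If $e\subseteq I$, then $w\theta_I(x)w^{-1}=\theta_J(x)$ for all
$x\in I$. \label{f2}
\end{enumerate}
The map $\pi$ is the inclusion if $J=e$, and otherwise is taken from a
fixed finite table for the types $H_3$ and $H_4$.
\end{lemma}

\begin{proof}
For $J=e$ this holds by admissibility. Let $J$ have type $H_3$ or $H_4$; we
treat $H_3$ first. The geometric representation of $W_J$ is defined over
$\mathbb{Q}(\sqrt5)$. Passing to its Galois conjugate preserves the
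dimension of the fixed space of every subgroup. So the conjugate
representation realizes $W_J$ as an irreducible real reflection group with
the same reflections and the same parabolic subgroups. Let $J'$ be a set
of simple reflections for it. By its rank and order, $J'$ has the same
type as $J$. Let $\theta_J$ be the automorphism with $\theta_J(J)=J'$.

If $e\not\subseteq I$, then all labels in $I$ are $2$ or $3$, and $I$ is
conjugate to a subset of $J'$ by Lemma \ref{lm:sharp}. This gives
\eqref{f1}. The choices involved can be made once for each of the two
types.

In the conjugate representation $rs$ is a rotation through $\pm4\pi/5$, so
$e$ is not $J'$--sharp. Since $W_e$ is $J'$--parabolic, it follows that
$\theta_e(e)$ is $J'$--sharp. Now let $e\subseteq I$, so that $I$ has type
$I_2(5)$, $I_2(5)\times A_1$ or $H_3$. The edge $\theta_I(e)$ is conjugate
to $\theta_e(e)$; when $I$ has type $H_3$ this is the case of \eqref{f2}
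already treated. The other labels in $I$ are $2$ or $3$. As in the proof of
Lemma \ref{lm:sharp}, the set $\theta_I(I)$ is then a set of simple
reflections for the $J'$--parabolic subgroup $W_I$, and is conjugate to a
subset of $J'$. The only subset of $J'$ of this type is $\theta_J(I)$.
Every symmetry of the matrix of $I$ is induced by an inner automorphism of
$W_I$, so the conjugating element can be chosen to satisfy \eqref{f2}.
\end{proof}

\begin{proposition}\label{prop:deform}
Let $e$ be $\Gamma$--flexible and let $\theta_e$ be admissible. There is an
injection $\delta\colon S\to W$ such that $\delta(S)$ is a Coxeter
generating set consisting of $S$--reflections, and the following hold.
\begin{enumerate}
\item For each $\Gamma$--clique $X\supseteq e$, the automorphism $\theta_X$
is defined, and $\delta|_X$ is $\theta_X$ followed by a conjugation.
\label{d1}
\item The edges with label at least $4$ in $S$, other than $e$, represent
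the same conjugacy classes with the same multiplicities as those in
$\delta(S)$, other than $\delta(e)$. \label{d2}
\item The matrix of $\delta(S)$, indexed by $S$, can be computed in
polynomial space from $M$, $\Gamma$ and $e$ alone. Its finite entries all
occur in $M$. \label{d3}
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $|S|$. Choose a maximal $J\in\Js$, say the first one
with respect to a fixed ordering of $S$. By maximality
$\st(J)=J\cup J^\perp$. For each $\Gamma$--component $B$ of $S-\st(J)$, let
$I_B$ be the set of elements of $J$ with a $\Gamma$--neighbor in $B$.
Flexibility says that $I_B\neq J$. Put
\[
L_B=I_B\cup J^\perp,\qquad S_B=B\cup L_B .
\]
Then $W$ is the fundamental group of a star of groups with central group
$W_{\st(J)}$, leaf groups $W_{S_B}$ and edge groups $W_{L_B}$. Let
$\Gamma_B$ be the graph induced by $\Gamma$ on $S_B$, with edges added so
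that $J^\perp$ becomes a clique. Note that $L_B$ is a $\Gamma_B$--clique.

\begin{claim}
If $e\subseteq I_B$, then $e$ is $\Gamma_B$--flexible in $S_B$.
\end{claim}

\begin{proof}[Proof of Claim]
Suppose that $K\in\Js$ lies in $S_B$, and that $D\subseteq S_B-\st(K)$ is
$\Gamma_B$--connected and contains a $\Gamma_B$--neighbor of every element
of $K$. If $D$ misses $J^\perp$, then no added edge is involved, contrary
to $\Gamma$--flexibility. So $D$ meets $J^\perp$, which shows that
$K\not\subseteq J$. As $K$ is irreducible and contains $e$, it must then
meet $B$.

Take $j\in J-I_B$. It is not in $K$ and has no neighbor in $B$, so
$j\notin\st(K)$. It is adjacent to both ends of every added edge. Hence
$D\cup\{j\}$ is $\Gamma$--connected and contains a $\Gamma$--neighbor of
every element of $K$. This again contradicts $\Gamma$--flexibility.
\end{proof}

Define $\delta=\theta_{\st(J)}$ on $\st(J)$. For each $B$, let
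$w_B\in W_J$ be given by Lemma \ref{lm:finite} applied to $I_B$. It
commutes with $J^\perp$. There are two cases.

If $e\not\subseteq I_B$, set $\delta(b)=w_Bbw_B^{-1}$ for $b\in B$. We have
$w_BL_Bw_B^{-1}=\delta(\pi(I_B)\cup J^\perp)$.

If $e\subseteq I_B$, the Claim and the induction hypothesis give a map
$\delta_B\colon S_B\to W_{S_B}$. By \eqref{d1} we may conjugate it in
$W_{S_B}$ so that it equals $\theta_{L_B}$ on $L_B$. Set
$\delta(b)=w_B\delta_B(b)w_B^{-1}$ for $b\in B$. By Lemma
\ref{lm:finite}\eqref{f2}, this formula then holds on all of $S_B$.

Lemma \ref{lm:glue} shows that $\delta(S)$ is a Coxeter generating set, and
by construction it consists of $S$--reflections.

For \eqref{d1}, suppose first that $X$ meets some $B$. Then
$e\subseteq I_B$ and $X$ is a $\Gamma_B$--clique, so the induction
hypothesis applies. Otherwise $X=I\cup P$ with $e\subseteq I\subseteq J$
and $P\subseteq J^\perp$. The assertion is clear if $I=J$, and is Lemma
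\ref{lm:finite}\eqref{f2} if not.

For \eqref{d2}, the edges in question that lie in $\st(J)$ lie in
$J^\perp$, and are fixed by $\delta$. Every other edge meets exactly one
$B$. If $e\not\subseteq I_B$, the edges meeting $B$ are conjugated by $w_B$
to the edges meeting $\delta(B)$. If $e\subseteq I_B$, apply \eqref{d2} to
$\delta_B$ and discard the edges of $J^\perp$ from both lists.

For \eqref{d3}, the entries within $\st(J)$ are unchanged. If
$e\not\subseteq I_B$, the entries within $B\cup J^\perp$ are unchanged, and
the entry $m_{bx}$, for $b\in B$ and $x\in I_B$, moves to the position
$(b,\pi(x))$. If $e\subseteq I_B$, the entries within $S_B$ are found by a
recursive call. All other off-diagonal entries are $\infty$. The recursion
has depth at most $|S|$ and each level uses polynomial space.
\end{proof}

When $e$ is flexible and $\Gamma$ is the defining graph, we say that the
matrix in \eqref{d3} is obtained from $M$ by an \emph{angle move} at $e$.

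\begin{theorem}\label{th:moves}
Reduced matrices $M$ and $M'$ define isomorphic Coxeter groups if and only
if a finite sequence of angle moves and twists takes $M$ to a matrix that
equals $M'$ after reindexing. All intermediate matrices have the rank of
$M$, and their finite entries occur in $M$.
\end{theorem}

\begin{proof}
Both moves preserve the group and the rank, and introduce no new finite
entries. Conversely, suppose that the groups are isomorphic. By Theorem
\ref{th:HM}, there are Coxeter generating sets $S$ and $R$ of one group,
with matrices $M$ and $M'$, such that $S$ consists of $R$--reflections.

Suppose that an edge $e$ of $S$ is not $R$--sharp. Its label is at least
$5$, and it is flexible by Lemma \ref{lm:flex}. The dihedral group $W_e$ is
$R$--parabolic, so it is generated by a conjugate $e'$ of an edge of $R$.
Choose an automorphism $\theta_e$ with $\theta_e(e)=e'$. If the label is
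even, we match the two elements of $e$ with those of $e'$ according to
their conjugacy classes in $W_e$. Then $\theta_e$ is admissible. By
Proposition \ref{prop:deform}, the edge $\delta(e)$ is $R$--sharp, and
$\delta(S)$ has one fewer edge that is not $R$--sharp. After finitely many
angle moves all edges are $R$--sharp, and Theorem \ref{th:Fi} supplies the
twists.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The lower bound was proved in Section \ref{sc:tokens}. For the upper bound,
first make the two matrices reduced, using Remark \ref{rm:red}. A
non-deterministic algorithm now applies angle moves and twists to the
first matrix, storing only the current matrix, and accepts if a guessed
reindexing turns it into the second. Flexibility can be tested in
polynomial space by running through the subsets of $S$, and each move can
be carried out in polynomial space. By Theorem \ref{th:moves} the algorithm
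is correct and the stored matrix has polynomial size. Savitch's theorem
\cite{Sa} makes it deterministic, still in polynomial space.
\end{proof}

We turn to the two applications mentioned in the introduction.

\begin{corollary}\label{co:conj}
Given a Coxeter matrix $M$ and two words $u,v$ in the generators, it is
\PSPACE--complete to decide whether $u$ and $v$ are conjugate in $W(M)$.
The corresponding problem for $\Art(M)$ is \PSPACE--hard.
\end{corollary}

\begin{proof}
Both lower bounds follow from Lemma \ref{lm:conj}. For the upper bound we
use the following consequence of \cite[Theorem A]{Ma}: conjugate elements
$u,v$ of a Coxeter group are joined by a sequence of elements of length at
most $\max(\ell(u),\ell(v))$, each conjugate to the next by an element of
$W_J$ for some spherical $J$. By the classification, elements of such
groups $W_J$ have length polynomial in the size of $M$. So the sequence can
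be guessed one term at a time. Each equality can be verified
non-deterministically in polynomial space, since a word represents the
identity if and only if it can be emptied by braid relations and deletions
of subwords $ss$ \cite{Ti}. Savitch's theorem finishes the proof.
\end{proof}

The last result uses a token system modeled on the Chinese rings puzzle.

\begin{corollary}\label{co:exp}
For each $n\geq2$ there are two Coxeter matrices of rank $10n+4$ that are
related by twists, but not by fewer than $2^{n-1}$ twists, even up to
reindexing.
\end{corollary}

\begin{proof}
Take places $o_i,p_i,q_i$ and one gate for each $i=1,\ldots,n$, where the
$i$th gate exchanges $p_i$ and $q_i$ and
\[
Z_i=\{o_i\}\cup\{p_j\mid j\leq i-2\}\cup\{q_j\mid j=i-1\}
\cup\{p_j,q_j\mid j\geq i\}.
\]
Let $A=\{p_1,\ldots,p_n\}$ and $A'=\{p_1,\ldots,p_{n-1},q_n\}$. Reading
$p_i$ as $0$ and $q_i$ as $1$, a step changes either the first digit of a
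binary word or the digit that follows its first $1$. The least number $d_n$
of steps from $0^n$ to $0^{n-1}1$ satisfies $d_1=1$ and $d_n=2d_{n-1}+1$,
because the last digit can change only when the others read $0^{n-2}1$.
Thus $A$ and $A'$ are $2^n-1$ steps apart. A step through the $i$th gate is
a twist of $Y'$ along $\{p_i,x_i,q_i\}$, so $M(A,A')$ and $M(A,A)$ are
related by twists. Their rank is $4n+2(3n+2)$.

Call $D\subseteq S_0$ a \emph{position} if its elements commute and it
consists of one element from each triple $\{p_i,x_i,q_i\}$. Let $\bar D$ be
the configuration obtained by replacing any $x_i$ in $D$ by $p_i$.
Definition \ref{def:matrix} makes sense for positions, and we examine a
twist of $M(D,D')$ along a set $J$.

If $|J|=1$ the matrix does not change. Otherwise
$x_i\in J\subseteq\{p_i,x_i,q_i\}$ for some $i$, and
$J^\perp=Z_i-\{p_i,q_i\}$. The set $S_0-(J\cup J^\perp)$ is connected, since
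the places form a clique and $x_j$ is adjacent to $o_j$ for each $j\neq i$.
Twisting a union of components and twisting the complementary union give
conjugate generating sets. So we may assume that the twisted set is a
union of some of $Y$ and $Y'$. If $Y$ is twisted, then
$D\subseteq J\cup J^\perp$, and $D$ is replaced by the position $w_JDw_J$.
This changes $\bar D$ by at most one step. The same holds for $Y'$.

Hence each twist lowers the distance between $\bar D$ and $\bar D'$ by at
most two. The only cliques of size $N+n$ in $M(D,D')$ are $D\cup Y$ and
$D'\cup Y'$, so this matrix is a reindexing of $M(A,A)$ only if $D=D'$.
Starting from $M(A,A')$, at least $\lceil(2^n-1)/2\rceil=2^{n-1}$ twists
are therefore needed.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} L.~Babai, \emph{Graph isomorphism in quasipolynomial time},
Proceedings of STOC 2016, 684--697.

\bibitem{BMMN} N.~Brady, J.~McCammond, B.~M\"uhlherr and W.~Neumann,
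\emph{Rigidity of Coxeter groups and Artin groups}, Geom. Dedicata
\textbf{94} (2002), 91--109.

\bibitem{CM} P.-E.~Caprace and B.~M\"uhlherr, \emph{Reflection rigidity of
$2$-spherical Coxeter groups}, Proc. Lond. Math. Soc. (3) \textbf{94}
(2007), 520--542.

\bibitem{CP} P.-E.~Caprace and P.~Przytycki, \emph{Twist-rigid Coxeter
groups}, Geom. Topol. \textbf{14} (2010), 2243--2275.

\bibitem{CF} M.~Clay and M.~Forester, \emph{Whitehead moves for
$G$--trees}, Bull. Lond. Math. Soc. \textbf{41} (2009), 205--212.

\bibitem{De} V.~V.~Deodhar, \emph{On the root system of a Coxeter group},
Comm. Algebra \textbf{10} (1982), 611--630.

\bibitem{Fi} E.~Fioravanti, \emph{The Twist Conjecture and the Isomorphism
Problem for Coxeter groups}, preprint, arXiv:2608.28348.

\bibitem{Fo} M.~Forester, \emph{Splittings of generalized
Baumslag--Solitar groups}, Geom. Dedicata \textbf{121} (2006), 43--59.

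\bibitem{GL} V.~Guirardel and G.~Levitt, \emph{Deformation spaces of
trees}, Groups Geom. Dyn. \textbf{1} (2007), 135--181.

\bibitem{HD} R.~A.~Hearn and E.~D.~Demaine, \emph{PSPACE-completeness of
sliding-block puzzles and other problems through the nondeterministic
constraint logic model of computation}, Theoret. Comput. Sci.
\textbf{343} (2005), 72--96.

\bibitem{HM} R.~B.~Howlett and B.~M\"uhlherr, \emph{Isomorphisms of Coxeter
groups which do not preserve reflections}, preprint, 2004.

\bibitem{Hu} J.~E.~Humphreys, \emph{Reflection groups and Coxeter groups},
Cambridge University Press, 1990.

\bibitem{Ma} T.~Marquis, \emph{Cyclically reduced elements in Coxeter
groups}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{54} (2021), 483--502.

\bibitem{MM} T.~Marquis and B.~M\"uhlherr, \emph{Angle-deformations in
Coxeter groups}, Algebr. Geom. Topol. \textbf{8} (2008), 2175--2208.

\bibitem{Mu} B.~M\"uhlherr, \emph{The isomorphism problem for Coxeter
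groups}, The Coxeter legacy, Amer. Math. Soc., 2006, 1--15;
arXiv:math/0506572.

\bibitem{MW} B.~M\"uhlherr and R.~Weidmann, \emph{Rigidity of skew-angled
Coxeter groups}, Adv. Geom. \textbf{2} (2002), 391--415.

\bibitem{Ra} D.~G.~Radcliffe, \emph{Rigidity of graph products of groups},
Algebr. Geom. Topol. \textbf{3} (2003), 1079--1088.

\bibitem{RT} J.~G.~Ratcliffe and S.~T.~Tschantz, \emph{Chordal Coxeter
groups}, Geom. Dedicata \textbf{136} (2008), 57--77.

\bibitem{Ri} R.~W.~Richardson, \emph{Conjugacy classes of involutions in
Coxeter groups}, Bull. Austral. Math. Soc. \textbf{26} (1982), 1--15.

\bibitem{Sa} W.~J.~Savitch, \emph{Relationships between nondeterministic
and deterministic tape complexities}, J. Comput. System Sci. \textbf{4}
(1970), 177--192.

\bibitem{SW} G.~S\'enizergues and A.~Wei\ss, \emph{The isomorphism problem
for finite extensions of free groups is in PSPACE}, Proceedings of ICALP
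2018.

\bibitem{Ti} J.~Tits, \emph{Le probl\`eme des mots dans les groupes de
Coxeter}, Symposia Mathematica, Vol.~1, Academic Press, 1969, 175--185.

\end{thebibliography}

\end{document}
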